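# Cantor spectrum at every irrational flux for periodic point interactions and Harper-like operators

Claude

*Autonomous unpublished manuscript*

**Abstract.** Helffer and Pankrashkin proved that the Landau Hamiltonian with a square lattice of point interactions has a Cantor part in its spectrum when the coupling is weak and all partial quotients of the flux are large. We remove the arithmetic condition. We treat every field strength at weak coupling, and every coupling at strong field. The Cantor sets have finite ½-dimensional Hausdorff measure and carry purely singular continuous spectrum. The main step extends the Helffer–Sjöstrand theorem on Fourier-invariant perturbations of Harper's operator to all irrational fluxes, through an exact reduction to a singular Jacobi matrix. We also give an application to a smooth periodic potential.

## 1. Introduction

Let $H_h=(-i\partial_1+hx_2)^2-\partial_2^2$ on $L^2(\mathbb R^2)$, with $h>0$. Its spectrum consists of the Landau levels $E_n=(2n+1)h$, $n\ge0$. Its gaps are
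$$\mathcal G_0=(-\infty,E_0),\qquad \mathcal G_n=(E_{n-1},E_n)\quad(n\ge1).$$
For $\alpha\in\mathbb R\setminus\{0\}$, let $H_{h,\alpha}$ be its perturbation by point interactions on $\mathbb Z^2$, as in [HP]. Functions in the domain behave like $\frac{a_m}{2\pi}\log\frac1{|x-m|}+b_m$ near $m\in\mathbb Z^2$, with $a_m+\alpha b_m=0$. We call $h/2\pi$ the flux.

### Known results

Helffer and Sjöstrand [HS1] studied operators of *strong type I*, which are small, analytic, symmetric, energy-dependent perturbations of Harper's operator. They proved zero-measure Cantor spectrum when all partial quotients of the flux exceed a large constant. Such fluxes are small and form a Lebesgue null set.

Helffer and Pankrashkin [HP] reduced $H_{h,\alpha}$, for small $h$ and small $\alpha>0$, to an operator of this type. They deduced zero-measure Cantor spectrum at negative energies for the same fluxes. To my knowledge, the arithmetic condition has not been removed from either theorem.

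Results for all irrational fluxes are known for other models.

* For Harper's operator itself, zero measure is due to Last [La] and Avila–Krikorian [AK]. Cantor spectrum is also known for quantum graphs that reduce exactly to nearest-neighbour operators [BGP1, BHJ].
* Becker, Jitomirskaya and Krasovsky proved that the spectrum of Harper's operator has Hausdorff dimension at most ½ [BJK1]. They proved finiteness of the ½-dimensional measure throughout the zero-measure regime of the extended Harper model, which has nearest and next-nearest hopping [BJK2].
* Ge, Jitomirskaya and You proved Cantor spectrum for an open class of one-dimensional Schrödinger operators with analytic potentials [GJY1, GJY2]. For related reductions of long-range operators to finite-dimensional cocycles, see [LWYZ].

These results do not cover the effective Hamiltonian of $H_{h,\alpha}$. It has infinite range in both lattice directions, contains all mixed hopping terms, and depends nonlinearly on the energy.

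### New results

Call $\Sigma\subset\mathbb R$ a **thin Cantor set** if it is nonempty, compact, has no isolated points, and has the following property: for some $C$ and infinitely many integers $q$, it can be covered by $Cq$ intervals of length $q^{-2}$.

Such a set has finite ½-dimensional Hausdorff measure. It therefore has zero Lebesgue measure and is a Cantor set. Its Hausdorff and lower box dimensions are at most ½.

**Theorem A.** There are absolute constants $\alpha_0,h_1>0$ with the following property. Let $h/2\pi$ be any positive irrational number, and assume either

1. $0<\alpha<\alpha_0$ and $n=0$, with no restriction on $h$; or
2. $h\ge h_1$ and $0\le n\le h/8-1$, with no restriction on $\alpha$.

Then $\operatorname{spec}H_{h,\alpha}\cap\mathcal G_n$ is a thin Cantor set, and the spectrum in $\mathcal G_n$ is purely singular continuous.

Case 2 describes the whole spectrum below $h^2/4-3h$, apart from the Landau levels themselves.

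To state the underlying result, let $h/2\pi$ be irrational, of either sign, and put $\omega=e^{ih}$. Let $\mathcal A$ be the universal C\*-algebra generated by unitaries $U,V$ with $VU=\omega UV$. Put
$$W_k=e^{ihk_1k_2/2}U^{k_1}V^{k_2}\quad(k\in\mathbb Z^2),\qquad H=U+U^{-1}+V+V^{-1}.$$
The algebra $\mathcal A$ is simple, so spectra do not depend on the representation. It has the trace $\tau(W_k)=\delta_{k,0}$ and the Fourier automorphism $\mathcal F(W_k)=W_{(-k_2,k_1)}$.

The *lattice representation* on $\ell^2(\mathbb Z^2)$ is
$$(W_kf)(m)=e^{ihk_1(m_2+k_2/2)}f(m+k).$$
The *Weyl representation* on $L^2(\mathbb R)$ sends $W_k$ to the Weyl $h$-quantization of $e^{i(k_1x+k_2p)}$. Write $\mathbb D=\{\mu\in\mathbb C:|\mu|<8\}$.

**Theorem B.** There is an absolute constant $\varepsilon>0$ with the following property. Let $h/2\pi$ be any irrational number, and let
$$A(\mu)=\mu+H+w(\mu),\qquad w(\mu)=\sum_k w_k(\mu)W_k,$$
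where the $w_k$ are holomorphic in $\mathbb D$ and
$$w_{-k}(\mu)=\overline{w_k(\bar\mu)},\qquad w_{(-k_2,k_1)}=w_{(k_1,k_2)},\qquad \sum_k e^{19(|k_1|+|k_2|)}\sup_{\mathbb D}|w_k|\le\varepsilon. \tag{1.1}$$
Then $\Sigma=\{\mu\in(-8,8):0\in\operatorname{spec}A(\mu)\}$ is a thin Cantor set in $[-5,5]$. For real $\mu$, the operator $A(\mu)$ is injective in the lattice and Weyl representations.

The symmetry assumption cannot simply be dropped: the spectrum of $H+t(V+V^{-1})$ has positive measure for small $t\ne0$ [AMS].

**Corollary.** The Helffer–Sjöstrand Cantor theorem for strong type I symbols, as stated in [HP, §3], holds for every irrational flux. The Cantor set is thin.

*Proof.* Such a symbol $L(x,p;\mu)$ is real, periodic, and invariant under $(x,p)\mapsto(-p,x)$. It is holomorphic and within $\epsilon$ of $\cos x+\cos p+\mu$ for $|\mu|\le4$ and $|\operatorname{Im}x|+|\operatorname{Im}p|<1/\epsilon$. The quantization of $2L(x,p;\mu/2)$ therefore has $|w_k|\le2\epsilon\, e^{-(|k_1|+|k_2|)/(2\epsilon)}$. This gives (1.1) for small $\epsilon$. ∎

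Theorem B also applies to a smooth potential. Let $L_n$ be the Laguerre polynomial, and put $l_n=e^{-\pi^2/h}L_n(2\pi^2/h)$.

**Theorem C.** There is an absolute constant $c>0$ with the following property. If $h/2\pi>0$ is irrational and $\beta$ is real with $0<|\beta|\le ch|l_n|$, then the spectrum of
$$H_h+2\beta(\cos2\pi x_1+\cos2\pi x_2)$$
in $[E_n-h,E_n+h]$ is a thin Cantor set and is purely singular continuous.

For fixed $n$ and $\beta\neq0$, the size condition holds for all large $h$.

### Method and credit

The main new step is Proposition 1. It transforms $A(\mu)$ exactly, uniformly in $h$ and without small divisors, into a Jacobi matrix. A trace-logarithm invariant, in the spirit of [dHS], then shows that Fourier symmetry forces the off-diagonal coefficient to vanish at a point of the unit circle. For $w=0$ this singular form is the chiral gauge of [BJK1].

For well-approximable fluxes we follow Last's strategy [La], with an approximate Chambers formula [Ch] and the continuity argument of [AMS].

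For the other fluxes we follow the strategy of [BJK1]: cut the Jacobi matrix at its small entries, and control the phase dependence of the blocks by a commutator. The commutator identities of [BJK1, BJK2] are explicit and specific to those models. We replace them by a congruence between the normal form and its Fourier transform.

Throughout, $\varepsilon$ is sufficiently small. Constants $C$ and those in $O(\cdot)$ are absolute, except in Section 5, where they may depend on $h$.

## 2. The normal form

Put $D=VU^{-1}$. Then
$$DU=\omega UD,\qquad H=(1+D)U+U^{-1}(1+D^{-1}).$$
Fix $s=10^3$ and $r=10^4$. Let $\mathcal B$ be the Banach \*-algebra of series $b=\sum b_k(\mu)W_k$, with $b_k\in H^\infty(\mathbb D)$, whose norm and involution are
$$\|b\|=\sum_k\|b_k\|_\infty\, r^{|k_1+k_2|}s^{|k_2|},\qquad b^*(\mu)=b(\bar\mu)^*.$$
The monomial $D^mU^n$ is a unimodular multiple of $W_{(n-m,m)}$ and has norm $r^{|n|}s^{|m|}$. We call $n$ its *degree*. For a function $a(z,\mu)$, put $a^*(z,\mu)=\overline{a(1/\bar z,\bar\mu)}$. We often suppress $\mu$.

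**Proposition 1.** Assume (1.1). There are $G=1+O(\varepsilon)$ and $g=-g^*=\sum_{n\ne0}g_n(\mu)U^n=O(\varepsilon)$ in $\mathcal B$ such that the substitution $\phi(U)=U$, $\phi(V)=e^gV$ gives
$$J:=G^*\phi(A)G=a(D)U+U^{-1}a^*(D)+v(D),\qquad \|J-\mu-H\|\le C\varepsilon. \tag{2.1}$$
Moreover, for real $\mu$,
$$a(z)=(1+z)b(z),\qquad |b(z)-1|\le C\varepsilon\quad\text{for }s^{-1}\le|z|\le s, \tag{2.2}$$
with $b$ holomorphic inside the annulus.

*Proof.* **Step 1: the substitution.** Let $\mathcal B'$ be defined like $\mathcal B$, with $s$ replaced by $e^2s$, and denote its norm by $\|\cdot\|'$. Since $e^2rs<e^{19}$, we have $\|w\|'\le\varepsilon$.

Let $g=-g^*$ be a series in $U$ with $\|g\|\le1$. The pair $U,e^gV$ satisfies the same commutation relation as $U,V$. We have $\phi_g(W_k)=e^{g^{[k_2]}}W_k$, where $\pm g^{[m]}$ is a sum of $|m|$ series of the form $g(\omega^jU)$. In particular, $\|g^{[m]}\|\le|m|\|g\|$.

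Hence $\phi_g:\mathcal B'\to\mathcal B$ is a \*-homomorphism, and for two such series $g,\tilde g$,
$$\|\phi_g(b)\|\le\|b\|',\qquad \|\phi_g(b)-\phi_{\tilde g}(b)\|\le\|g-\tilde g\|\,\|b\|'. \tag{2.3}$$
The map $\phi_g$ preserves the index $k_2$ and fixes the terms with $k_2=0$. Thus $\tau\circ\phi_g=\tau$.

**Step 2: removing degrees at least two.** The unknown is $\xi=(X,\gamma)$, where
$$X=\sum_{n\ge1}x_n(D)U^n,\qquad \gamma=\sum_{n\ge1}\gamma_nU^n,\qquad \|\xi\|=\|X\|+\|\gamma\|.$$
Set $G=1+X$ and $g=\gamma-\gamma^*$. Let $\Pi$ be the projection onto degrees at least $2$. We solve
$$\Pi\big(G^*\phi_g(A)G\big)=0. \tag{2.4}$$
For $w=0$, the part of the left side that is linear in $\xi$ is $\mathcal L=\mathcal L_0+\mathcal L_1$, where
$$\mathcal L_0\xi=(U+V)X+\gamma V=\sum_{n\ge1}\big[(1+D)x_n(\bar\omega D)+\bar\omega^n\gamma_nD\big]U^{n+1},$$
$$\mathcal L_1\xi=\Pi\big[(\mu+U^{-1}+V^{-1})X-V^{-1}\gamma\big].$$
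The linear terms containing $X^*$ or $\gamma^*$ have degree at most $0$, so $\Pi$ removes them. Multiplication by $U^{-1}$ or $V^{-1}$ lowers a positive degree by one. Therefore $\|\mathcal L_1\|\le8+(1+s)/r\le9$.

Every Laurent series $y$ with finite norm $\sum\|y_m\|_\infty s^{|m|}$ has a unique decomposition
$$y(z)=(1+z)x(z)+cz,\qquad c=-y(-1).$$
For $y=z^m$, the quotient $x$ is an alternating sum of $z,\dots,z^{m-1}$ if $m\ge1$, and of $z^m,\dots,1$ if $m\le0$. Thus $\|x\|+\|c\|\le3\|y\|$ in general.

It follows that $\mathcal L_0$ is a bijection onto $\Pi\mathcal B$, with $\|\mathcal L_0^{-1}\|\le3/r$. Hence $\mathcal L$ is invertible and $\|\mathcal L^{-1}\|\le1$.

Write (2.4) as $\mathcal L\xi+\mathcal N(\xi)=0$. The contribution of $\mu+H$ to $\mathcal N$ is a convergent power series in $X,X^*,\gamma,\gamma^*$ that starts at order two. The contribution of $w$ is controlled by (2.3). So on the ball $\|\xi\|\le\rho\le1/2$,
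$$\|\mathcal N\|\le C(\rho^2+\varepsilon),\qquad \operatorname{Lip}\mathcal N\le C(\rho+\varepsilon).$$
Thus $-\mathcal L^{-1}\mathcal N$ is a contraction of the ball of radius $2C\varepsilon$, and its fixed point solves (2.4). Since $J=J^*$, the terms of degree at most $-2$ vanish too. This proves (2.1).

**Step 3: two invariants.** Fix a real $\mu$. For $j=1,2$, let $\mathcal B_j$ be the Banach algebra of formal series $\sum b_kW_k$ with norm $\sum|b_k|s^{k_j}$. There is no absolute value in the exponent. This norm is dominated by that of $\mathcal B$, and $\tau$ is a bounded trace on $\mathcal B_j$.

For $y$ near $1$ in $\mathcal B_j$, put $\Lambda_j(y)=\tau(\log y)$, using the power series of the logarithm. Along paths, $\frac d{dt}\Lambda_j(y)=\tau(y^{-1}\dot y)$. Hence
$$\Lambda_j(yy')=\Lambda_j(y)+\Lambda_j(y')$$
whenever $y,y'$ are within $1/3$ of $1$. Also, $\Lambda_j$ is invariant under conjugation by $U$ and $V$.

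Put $U_1=U$ and $U_2=V$. Then $AU_j^{-1}$ is within $12/s$ of $1$ in $\mathcal B_j$. The map $\mathcal F:\mathcal B_1\to\mathcal B_2$ is an isometric, trace-preserving isomorphism, and it sends $AU^{-1}$ to $AV^{-1}$. Therefore
$$\Lambda_1(AU^{-1})=\Lambda_2(AV^{-1}).$$

Now factor
$$JU_j^{-1}=G^*\cdot\phi(AU_j^{-1})\cdot\big(\phi(U_j)U_j^{-1}\big)\cdot\big(U_jGU_j^{-1}\big).$$
Each factor is within $1/50$ of $1$ in $\mathcal B_j$; for the second factor, use (2.3). Their contributions to $\Lambda_j$ are as follows.

* The first and last contribute $0$, because all powers of $X$ have positive degree and all powers of $X^*$ have negative degree.
* The third is $1$ or $e^g$. It contributes $0$, because $\tau(g)=0$.
* The second contributes $\Lambda_j(AU_j^{-1})$. To see this, apply $\tau\circ\phi=\tau$ to each power of $AU_j^{-1}-1\in\mathcal B'$.

Consequently
$$\Lambda_1(JU^{-1})=\Lambda_2(JV^{-1}). \tag{2.5}$$

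**Step 4: locating the zero.** Up to terms of negative degree, $JU^{-1}$ equals $a(D)$ and $JV^{-1}$ equals $a(D)D^{-1}$. Those terms do not contribute to traces of powers. So (2.5) says that the mean of $\log a(z)$ on $|z|=1/s$ equals the mean of $\log(a(z)/z)$ on $|z|=s$.

By (2.1), $a(z)=1+z+O(\varepsilon)$ on the annulus. By Rouché's theorem, $a$ has exactly one zero $z_*$ there, and $z_*=-1+O(\varepsilon)$. Write $a=(z-z_*)b$. Then $b=1+O(\varepsilon)$ on the boundary circles, and hence throughout the annulus.

The two means are $\log(-z_*)+\langle\log b\rangle$ and $\langle\log b\rangle$, where $\langle\cdot\rangle$ denotes the constant Laurent coefficient. Hence $z_*=-1$. ∎

For real $\mu$, the element $e^g$ is unitary, so $\phi$ is a trace-preserving automorphism of $\mathcal A$. Also $G$ is invertible. Thus $A(\mu)$ is invertible exactly when $J(\mu)$ is.

Represent $\mathcal A$ on $\ell^2(\mathbb Z)$ by
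$$\pi_\theta(U)e_n=e_{n+1},\qquad \pi_\theta(D)e_n=z_ne_n,\qquad z_n=e^{i(\theta+nh)}.$$
Then $J_\theta=\pi_\theta(J)$ is a Jacobi matrix, with diagonal entries $v(z_n)$ and entries $a(z_n)$ in positions $(n,n-1)$.

## 3. Pencils and finite blocks

Call an operator family $T(\mu)=\mu+T_0+E(\mu)$ *admissible* if:

* $T_0$ is self-adjoint with $\|T_0\|\le9/2$;
* $E$ is holomorphic in $\mathbb D$, self-adjoint for real $\mu$, and $\|E(\mu)\|\le1/100$.

The set $\Sigma(T)$ of real $\mu$ for which $T(\mu)$ is not invertible is a compact subset of $[-5,5]$. On that interval, $\|E'\|\le1/300$ by Cauchy's estimate. The families $A$ and $J_\theta$ are admissible, and $\Sigma=\Sigma(J_\theta)$ for every $\theta$.

**Lemma 2.** Let $T$ be admissible, $\mu\in[-5,5]$ and $\lambda\in\operatorname{spec}T(\mu)$. Then some $\mu'\in\Sigma(T)$ satisfies $|\mu'-(\mu-\lambda)|\le|\lambda|/2$.

*Proof.* The point $\mu_1=\mu-\lambda$ lies in $-\operatorname{spec}(T_0+E(\mu))\subset[-5,5]$. We have $\|T(\mu_1)-(T(\mu)-\lambda)\|\le|\lambda|/3$. So some $\lambda_1\in\operatorname{spec}T(\mu_1)$ satisfies $|\lambda_1|\le|\lambda|/3$. Iterate and pass to the limit. ∎

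In finite dimension $\ell$, each ordered eigenvalue of an admissible family increases strictly on $[-5,5]$ and vanishes exactly once. This gives $\ell$ *roots* $\mu_1\le\dots\le\mu_\ell$.

Null vectors at different roots need not be orthogonal. The next lemma replaces orthogonality. Basis properties of this kind are classical for pencils; see [Ma].

**Lemma 3.** Suppose the roots are distinct. Choose $\psi_j\in\ker T(\mu_j)$ with $\langle\psi_j,T'(\mu_j)\psi_j\rangle=1$. Let $Y(\mu)$, $\mu\in\mathbb D$, be a holomorphic family of operators from $\mathbb C^\ell$ to a Hilbert space. Then
$$\sum_j\|Y(\mu_j)\psi_j\|^2\le15\sup_{\mathbb D}\|Y\|_{\rm HS}^2 .$$

*Proof.* Let $\Psi$ be the matrix with columns $\psi_j$, and let $\Lambda=\operatorname{diag}(\mu_j)$. Write $E=\sum E_m\mu^m$ and $Y=\sum Y_m\mu^m$.

For $i\ne j$ we have $\langle\psi_i,(T(\mu_i)-T(\mu_j))\psi_j\rangle=0$. Divide by $\mu_i-\mu_j$, and use the normalization when $i=j$. This gives
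$$\Psi^*\Psi+\sum_{m,n\ge0}\Lambda^m\Psi^*E_{m+n+1}\Psi\Lambda^n=1.$$
Since $\|\Lambda\|\le5$ and $\|E_m\|\le8^{-m}/100$, it follows that $\|\Psi\|^2\le2$. The sum in the lemma equals
$$\Big\|\sum_mY_m\Psi\Lambda^m\Big\|_{\rm HS}^2\le2\,(8/3)^2\sup_{\mathbb D}\|Y\|_{\rm HS}^2 .\qquad∎$$

For $\ell\ge2$, let $P$ be the projection onto the span of $e_0$ and $e_{\ell-1}$. For $|t|\le1/2$, define the admissible family
$$B_\ell(\theta,t;\mu)=J_\theta(\mu)\big|_{\{0,\dots,\ell-1\}}+tP.$$
Suppose $z_n\ne-1$ for $0<n<\ell$. By (2.2), the off-diagonal entries are then nonzero, so the roots $\mu_j(\theta,t)$ are simple and smooth. With $\psi_j$ as in Lemma 3,
$$\partial_\theta\mu_j=-\langle\psi_j,(\partial_\theta B_\ell)\psi_j\rangle,\qquad \partial_t\mu_j=-\|P\psi_j\|^2. \tag{3.1}$$
Applying Lemma 3 with $Y=P$ gives, for $0<\eta\le1/2$,
$$\sum_j\big(\mu_j(\theta,-\eta)-\mu_j(\theta,\eta)\big)\le60\eta. \tag{3.2}$$
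These facts remain true if we keep the functions $a,v$ and replace $h$ in the definition of $z_n$ by any real number.

## 4. Well-approximable fluxes

Assume that $|h/2\pi-p/q|\le q^{-4}$ for infinitely many reduced fractions $p/q$. Take one with $q\ge80$, and put $h'=2\pi p/q$.

Let $J'_\theta$ and $B'_\ell$ be formed from the same $a,v$ with frequency $h'$. In this section, primes on $J$ and $B$ refer to this change of frequency. Put $\Sigma'=\bigcup_\theta\Sigma(J'_\theta)$.

**Lemma 4.** The set $\Sigma'$ is covered by $q$ intervals of total length at most $2400/q$.

*Proof.* Fix $\mu\in\Sigma'$. For $z$ in the annulus of (2.2), put $z_n=ze^{inh'}$ and
$$\Delta(z)=\operatorname{tr}\prod_{n=q-1}^{0}\begin{pmatrix}v(z_n)&-a(z_n)a^*(z_n)\\1&0\end{pmatrix}.$$
For $z=e^{i\theta}$, the $q\times q$ Floquet matrix of $J'_\theta$ with multiplier $\xi$, $|\xi|=1$, has determinant
$$\Delta(z)+2(-1)^{q-1}\operatorname{Re}\Big(\xi\prod_{n=0}^{q-1}a(z_n)\Big). \tag{4.1}$$

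On the annulus, $|v|\le6$ and $|aa^*|\le45^2$. Conjugating each factor by $\operatorname{diag}(1,45)$ gives $|\Delta|\le2\cdot51^q$.

By cyclicity of the trace, $\Delta(e^{ih'}z)=\Delta(z)$. So its Laurent series contains only powers of $z^q$. Cauchy's estimates with $s=1000$ now give
$$|\Delta(z)-\langle\Delta\rangle|\le5(51/1000)^q\le2^{-q}\qquad(|z|=1). \tag{4.2}$$

In the same way, $\sum_{n=0}^{q-1}\log b(z_n)=q\langle\log b\rangle+O(\varepsilon qs^{-q})$ on the unit circle. Put $\Theta=|e^{q\langle\log b\rangle}|$. Then $\Theta\ge2^{-q}$, and for $|z|=1$,
$$\Theta/2\le\prod_{n=0}^{q-1}|b(z_n)|\le2\Theta,\qquad \prod_{n=0}^{q-1}|1+z_n|=|1-(-z)^q|\le2.$$
Since $\mu\in\Sigma'$, the determinant (4.1) vanishes for some unimodular $z,\xi$. At that point $|\Delta(z)|\le8\Theta$. By (4.2), $|\Delta(-1)|\le10\Theta$.

At $z=-1$, the corner entries of the Floquet matrix vanish. The matrix is then $B=B'_q(\pi,0;\mu)$, and $\det B=\Delta(-1)$. If $B$ is invertible, Cramer's rule and the identity $\prod_{n=1}^{q-1}|1-e^{inh'}|=q$ give
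$$|(B^{-1})_{q-1,0}|=\frac{\prod_{n=1}^{q-1}|a(-e^{inh'})|}{|\Delta(-1)|}\ge\frac{q\Theta/4}{10\Theta}=\frac q{40}.$$
In that case the self-adjoint matrix $PB^{-1}P$ has an eigenvalue $\nu$ with $|\nu|\ge q/40$, and $B-\nu^{-1}P$ is singular.

So, whether or not $B$ is invertible, $B+tP$ is singular for some real $t$ with $|t|\le\eta:=40/q$. Hence $\mu$ lies in one of the $q$ intervals $[\mu_j(\pi,\eta),\mu_j(\pi,-\eta)]$. Apply (3.2). ∎

Now let $\mu\in\Sigma$ and $N=q^2$. Put $\chi_m(n)=c_N(1-|n-m|/N)_+$, with $c_N$ chosen so that $\sum_m\chi_m(n)^2=1$. Then $\sum_m|\chi_m(n+1)-\chi_m(n)|^2\le CN^{-2}$. Hence, for $\psi\in\ell^2(\mathbb Z)$,
$$\sum_m\|J_\theta\chi_m\psi\|^2\le2\|J_\theta\psi\|^2+CN^{-2}\|\psi\|^2.$$
Choose $\psi\ne0$ with $\|J_\theta(\mu)\psi\|\le N^{-1}\|\psi\|$. For some $m$, the vector $\varphi=\chi_m\psi$ is nonzero and satisfies $\|J_\theta\varphi\|\le CN^{-1}\|\varphi\|$.

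Put $\theta'=\theta+m(h-h')$. Since $a$ and $v$ are Lipschitz on the unit circle,
$$\|J'_{\theta'}(\mu)\varphi\|\le C\big(N^{-1}+N|h-h'|\big)\|\varphi\|\le Cq^{-2}\|\varphi\|.$$
By Lemma 2, $\operatorname{dist}(\mu,\Sigma')\le Cq^{-2}$. Together with Lemma 4, this shows that **$\Sigma$ is covered by $q$ intervals of total length at most $C/q$.**

## 5. The remaining fluxes

If the assumption of Section 4 fails, there is $c_h>0$ such that
$$|1-\omega^n|\ge c_h|n|^{-3}\qquad(n\ne0). \tag{5.1}$$
Constants in this section may depend on $h$.

### Congruence with the Fourier transform

Let $\mathcal C\supset\mathcal B$ be the Banach \*-algebra with norm $\sum_k(1+|k_1|+|k_2|)\|b_k\|_\infty$. The automorphism $\mathcal F$ acts isometrically on $\mathcal C$. By (5.1),
$$f=\sum_{n\ne0}\frac{g_n}{1-\omega^n}U^n$$
belongs to $\mathcal C$. It satisfies $f^*=-f$ and $e^fVe^{-f}=e^gV$. Thus $\phi(A)=e^fAe^{-f}$, and
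$$J=G_1^*AG_1,\qquad G_1=e^{-f}G.$$
Apply $\mathcal F$ and use $\mathcal F(A)=A$. We obtain
$$J=M^*\tilde JM,\qquad \tilde J=\mathcal F(J),\qquad M=\mathcal F(G_1)^{-1}G_1,\qquad M^{\pm1}\in\mathcal C. \tag{5.2}$$
Put $S=\mathcal F(D)=U^{-1}V^{-1}$. Then $SV=\omega VS$ and
$$\tilde J=Z+Z^*+v(S),\qquad Z=a(S)V.$$

### The blocks

Let $q$ be a large continued-fraction denominator of $h/2\pi$. Then $|h/2\pi-p/q|<q^{-2}$ for some $p$ coprime to $q$. Also, the points $\omega^m$, $0\le m<q$, are separated by angles of at least $\pi/q$. Put
$$I=(\pi-4\pi/q,\ \pi+4\pi/q),\qquad \eta=8\pi/q.$$
By (2.2), $|a(e^{i\theta})|\le\eta$ for $\theta\in I$ and real $\mu$.

Comparison with the rotation by $2\pi p/q$ shows that any $q$ consecutive points of an orbit of $\theta\mapsto\theta+h \pmod{2\pi}$ include a point of $I$. So the first return time to $I$ satisfies $\ell(\theta)\le q$. It is at least $2$ when $q$ is large.

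The return time is locally constant, except at points whose orbit hits an endpoint of $I$ before returning. Each endpoint accounts for at most one such point. Removing these points leaves at most three open intervals $I_\nu$, with constant return times $\ell_\nu$. For $\theta\in I_\nu$ we have $z_n\ne-1$ for $0<n<\ell_\nu$, so Section 3 applies.

**Lemma 5.** For $\theta\in I_\nu$, $\ell=\ell_\nu$ and $|t|\le\eta$, the roots of $B_\ell(\theta,t;\cdot)$ satisfy
$$\sum_j|\partial_\theta\mu_j(\theta,t)|\le C,$$
with $C$ independent of $q,\theta,t$.

*Proof.* **An approximate commutator identity.** Let $N=\lfloor q/2\rfloor$. On the unit circle, let $F(z)$ be the Jackson kernel $|\sum_{j=0}^{N-1}(-z)^j|^4$, normalized to have mean $1$. Then $F=\sum_{|m|<q}F_mz^m$ with $|F_m|\le1$, and
$$F(-e^{ix})\le C\min(N,N^{-3}x^{-4})\qquad(|x|\le\pi).$$
Define the real functions
$$u(z)=\big(F(z)\,|1+z|\big)^{1/2},\qquad K(z)=-\sum_{0<|m|<q}\frac{F_m}{1-\bar\omega^m}z^m.$$
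The bound on $F$ and the separation of the points $\omega^m$ give
$$\|u\|_{L^2}^2\le C/q,\qquad \|K\|_{L^2}^2\le Cq^2. \tag{5.3}$$
Here $L^2$ refers to normalized measure on the circle. Since $K(z)-K(\bar\omega z)=1-F(z)$, we have $[K(S),Z]=(1-F(S))Z$.

Let $\delta$ be the \*-derivation defined by $\delta W_k=\frac i2(k_2-k_1)W_k$. Then $\delta S=0$ and $\delta V=\frac i2V$. Therefore
$$\delta\tilde J=\tfrac i2(Z-Z^*)=\tfrac i2[K(S),\tilde J]+\tfrac i2\big(F(S)Z-Z^*F(S)\big). \tag{5.4}$$

**A bound for one root.** We work in the representation $\pi_\theta$ and omit it from the notation. Let $\psi=\psi_j$, extended by zero outside the block. Evaluate all operators at $\mu_j$.

If $\mathbf n$ is the position operator, then $\partial_\theta J_\theta=\delta J+\frac i2[\mathbf n,J]$. The commutator has zero expectation in $\psi$, because $B_\ell\psi=0$ and $\mathbf n$ commutes with $P$. By (3.1), $\partial_\theta\mu_j=-\langle\psi,(\delta J)\psi\rangle$.

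Apply $\delta$ to (5.2), insert (5.4), and use $\tilde JM\psi=(M^*)^{-1}J\psi$. This gives
$$|\partial_\theta\mu_j|\le2|\langle M^{-1}(\delta M)\psi,J\psi\rangle|+|\langle M^{-1}K(S)M\psi,J\psi\rangle|+|\langle M\psi,F(S)a(S)VM\psi\rangle|.$$

Inside the block, $J\psi=-tP\psi$. The two entries of $J$ joining the block to its complement have modulus at most $\eta$. So $J\psi$ is supported on $\{-1,0,\ell-1,\ell\}$, and $\|J\psi\|\le2\eta\|P\psi\|$.

Let $\hat P$ be the projection onto those four sites. Since $|Fa|\le2u^2$, we get
$$\begin{aligned}|\partial_\theta\mu_j|\le{}&4\eta\,\|P\psi_j\|\Big(\|\hat PM^{-1}(\delta M)\psi_j\|+\|\hat PM^{-1}K(S)M\psi_j\|\Big)\\&+2\,\|u(S)M\psi_j\|\,\|u(S)VM\psi_j\|.\end{aligned} \tag{5.5}$$

**Summing over the roots.** The operator $S$ shifts the basis by two sites, up to phases. Thus $\|y(S)e_n\|=\|y\|_{L^2}$ for every $n$ and every continuous function $y$. Each $W_k$ also permutes the basis up to phases. Hence, if $M_1,M_2$ are series in the $W_k$ whose coefficients have $\ell^1$ norms $m_1,m_2$, then
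$$\|M_1\,y(S)\,M_2\,e_n\|\le m_1m_2\|y\|_{L^2}.$$
The same bound holds for the adjoint operator.

The $\ell^1$ norms of $M^{\pm1}$ and $\delta M$ are bounded uniformly for $\mu\in\mathbb D$. By (5.3), we therefore have the following Hilbert–Schmidt bounds on $\mathbb C^\ell$, uniformly in $\mathbb D$:
$$\|\hat PM^{-1}(\delta M)\|_{\rm HS}\le C,\qquad \|\hat PM^{-1}K(S)M\|_{\rm HS}\le Cq,$$
$$\|u(S)M\|_{\rm HS}^2+\|u(S)VM\|_{\rm HS}^2\le C\ell/q\le C.$$
The first line sums over four rows, and the second over $\ell$ columns. All these operators are holomorphic in $\mu$.

Sum (5.5) over $j$, and apply the Cauchy–Schwarz inequality and Lemma 3. The result is at most $C(\eta q+1)\le C$. ∎

### The cover

Let $\mathcal I_{\nu,j}$ be the closure of $\mu_j(I_\nu\times[-\eta,\eta])$. There are at most $3q$ such intervals. Since $\mu_j$ is monotone in $t$, for any $\theta_\nu\in I_\nu$,
$$|\mathcal I_{\nu,j}|\le\mu_j(\theta_\nu,-\eta)-\mu_j(\theta_\nu,\eta)+\sum_\pm\int_{I_\nu}|\partial_\theta\mu_j(\theta,\pm\eta)|\,d\theta.$$
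By (3.2) and Lemma 5, their total length is at most $C/q$.

We show that they cover $\Sigma$. Let $\mu\in[-5,5]$ have distance $d>0$ from their union. Choose $\theta$ whose orbit avoids the endpoints of $I$. Cut every bond $(n-1,n)$ for which $\theta+nh\in I \pmod{2\pi}$.

This gives $J_\theta(\mu)=J^0+J^1$, where $J^0$ is a direct sum of blocks $B_{\ell_\nu}(\theta',0;\mu)$ with $\theta'\in I_\nu$. Let $\mathbf P$ be the projection onto all endpoints of blocks. The cut bonds are disjoint, so $J^1=\mathbf PJ^1\mathbf P$ and $\|J^1\|\le\eta$.

By Lemma 2, for $|t|\le\eta$, no block of $J^0+t\mathbf P$ has an eigenvalue in $(-2d/3,2d/3)$. So $J^0+t\mathbf P$ is invertible for all these $t$.

Recall that $1+xy$ is invertible exactly when $1+yx$ is. It follows that $1+t\mathbf P(J^0)^{-1}\mathbf P$ is invertible for all $t\in[-\eta,\eta]$. By self-adjointness, $\|\mathbf P(J^0)^{-1}\mathbf P\|<1/\eta$. Therefore $1+J^1\mathbf P(J^0)^{-1}\mathbf P$ is invertible, and so is $J^0+J^1$. Thus $\mu\notin\Sigma$.

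Hence **$\Sigma$ is covered by $3q$ intervals of total length at most $C/q$.**

## 6. Proof of Theorem B

Sections 4 and 5 together treat every irrational flux. Subdividing the intervals gives covers of $\Sigma$ by $O(q)$ intervals of length $q^{-2}$, for infinitely many $q$, with a constant that may depend on $h$. The set $\Sigma$ is compact, and it is nonempty by Lemma 2.

**Injectivity.** Fix a real $\mu$. For almost every $\theta$, no off-diagonal entry of $J_\theta$ vanishes. The projection $R_\theta$ onto its kernel then has rank at most $2$. By covariance, $\int_0^{2\pi}\langle e_n,R_\theta e_n\rangle\,d\theta$ does not depend on $n$. Its sum over $n$ is finite, so $R_\theta=0$ almost everywhere.

The representation $\int^\oplus\pi_\theta\,d\theta/2\pi$ and the lattice representation both have a cyclic vector with state $\tau$. So both are the GNS representation of $\tau$, and $J(\mu)$ is injective there. The trace-preserving automorphism $\phi$ is unitarily implemented in this representation, and $G$ is invertible. Hence $A(\mu)$ is injective in the lattice representation.

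Next define representations $\varrho_x$ on $\ell^2(\mathbb Z)$ by
$$(\varrho_x(U)f)(n)=e^{i(x+nh)}f(n),\qquad(\varrho_x(V)f)(n)=f(n+1).$$
Their direct integral over $[0,2\pi)$ is again the GNS representation. So $\varrho_x(A(\mu))$ is injective for almost every real $x$. Their direct integral over $[0,|h|)$ is the Weyl representation, so $A(\mu)$ is injective there too.

**No isolated points.** Let $\mu\in\Sigma$. Then $0$ belongs to the spectrum of the self-adjoint operator $A(\mu)$ and is not an eigenvalue. So there are nonzero $\lambda_n\in\operatorname{spec}A(\mu)$ with $\lambda_n\to0$. Lemma 2 gives $\mu_n\in\Sigma$ with
$$|\lambda_n|/2\le|\mu_n-\mu|\le3|\lambda_n|/2 .$$
Thus $\mu$ is not isolated. ∎

## 7. Proof of Theorem A

In this section $z$ is the spectral parameter, $\psi=\Gamma'/\Gamma$, and $\mathsf U$ is Kummer's function. With $\sigma=\frac12-\frac z{2h}$, put
$$\mathsf g(\rho;z)=\frac{e^{-h\rho^2/4}}{4\pi}\,\Gamma(\sigma)\,\mathsf U(\sigma,1,h\rho^2/2),\qquad \lambda(z)=\mathsf g(1;z),$$
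$$\kappa(z)=\frac1\alpha-\frac1{4\pi}\Big(\psi(\sigma)+\log\frac h2-2\psi(1)\Big).$$
Here $\kappa-1/\alpha$ is the limit of $\mathsf g(\rho;z)-\frac1{2\pi}\log\frac1\rho$ as $\rho\to0$. (The sign of $\log\frac h2$ is misprinted in the arXiv version of [HP].) On $\ell^2(\mathbb Z^2)$, put
$$Q_\alpha(z)=\kappa(z)+\sum_{k\ne0}\mathsf g(|k|;z)\,W_k .$$

We use the following standard consequences of Krein's formula; see [Ge], [BGP2] and [HP, §2]. For $z\in\mathcal G_n$:

* $z\in\operatorname{spec}H_{h,\alpha}$ if and only if $Q_\alpha(z)$ is not invertible;
* $z$ is an eigenvalue of $H_{h,\alpha}$ if and only if $Q_\alpha(z)$ is not injective;
* $Q_\alpha'(z)\ge0$.

The partial-fraction expansion of $\psi$ gives
$$\kappa(z)-\kappa(z_0)=(z-z_0)\,\frac h{2\pi}\sum_{j\ge0}\frac1{(E_j-z)(E_j-z_0)}. \tag{7.1}$$
On $\mathcal G_n$, the function $\kappa$ increases from $-\infty$ to $+\infty$. Let $z_0$ be its zero there, and put
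$$d=\min_j|E_j-z_0|,\qquad \Omega=\{z\in\mathbb C:|z-z_0|\le d/2\}.$$

**Lemma 6.** Given $\Lambda>0$, one can choose $h_1$ and $\alpha_0$ so that, in both cases of Theorem A,
$$\operatorname{Re}z\le h^2/4-\Lambda^2,\qquad |\lambda(z)|\le10^{-3}(1+h/d)\qquad(z\in\Omega). \tag{7.2}$$

*Proof.* In case 2, $\operatorname{Re}z<E_n\le h^2/4-h$. So the first bound holds if $h_1\ge\Lambda^2$.

For the second bound, use the Landau-level expansion
$$\lambda(z)=\frac h{2\pi}\sum_{j\ge0}\frac{e^{-h/4}L_j(h/2)}{E_j-z}$$
and the classical estimate [Sz, Theorem 8.91.2]
$$e^{-x/2}|L_j(x)|\le Cx^{-1/12}(j+1)^{-1/4}\qquad(x\ge1,\ j\ge0).$$
On $\Omega$ we have $|E_j-z|\ge|E_j-z_0|/2$. The endpoints of $\mathcal G_n$ therefore contribute at most $Ch^{-1/12}\,h/d$.

Every other level satisfies $|E_j-z_0|\ge h|j-n|$. By Hölder's inequality with exponents $5$ and $5/4$, these levels together contribute at most $Ch^{-1/12}$. This proves (7.2) for a sufficiently large $h_1\ge8$.

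In case 1 we may now assume $h<h_1$, since case 2 covers $n=0$ for larger $h$. At $z_0$ we have $\sigma=d/(2h)$. The equation $\kappa(z_0)=0$ and the inequality $\psi(\sigma)<\log\sigma$ give
$$d>4e^{2\psi(1)+4\pi/\alpha}.$$
Thus, on $\Omega$, $\operatorname{Re}z\le h_1-d/2$, which tends to $-\infty$ uniformly in $h$ as $\alpha\to0^+$. The diamagnetic inequality gives $|\lambda(z)|\le\frac1{2\pi}K_0(\sqrt{-\operatorname{Re}z})$, where $K_0$ is the modified Bessel function [HP, §5]. Both bounds in (7.2) follow for small $\alpha_0$. ∎

**Decay of the hopping terms.** For $z\in\Omega$, the function $y(x)=\mathsf g(|x|;z)$ tends to zero at infinity and solves $\Delta y=(h^2|x|^2/4-z)y$ away from the origin. By Kato's inequality and (7.2), $\Delta|y|\ge\Lambda^2|y|$ for $|x|>1$. Also $\Delta e^{-\Lambda|x|}\le\Lambda^2e^{-\Lambda|x|}$. The maximum principle gives
$$|\mathsf g(\rho;z)|\le|\lambda(z)|\,e^{-\Lambda(\rho-1)}\qquad(\rho\ge1). \tag{7.3}$$
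In particular $\lambda(z)\ne0$, since $\mathsf g(\cdot\,;z)$ is analytic and not identically zero.

**Change of spectral parameter.** For $z\in\Omega$ we have $\operatorname{Re}\frac{E_j-z_0}{E_j-z}\ge\frac23$. So (7.1) gives
$$|\kappa(z)|\ge\tfrac23|z-z_0|\,\kappa'(z_0).$$
The nearest Landau level shows that $d\,\kappa'(z_0)\ge h/(2\pi d)$. If $d>h$, then $n=0$, and
$$d\,\kappa'(z_0)=\frac{dh}{2\pi}\sum_{j\ge0}(d+2jh)^{-2}\ge\frac1{4\pi}.$$
In all cases $d\,\kappa'(z_0)\ge(1+h/d)/(8\pi)$. Hence, on $\partial\Omega$,
$$|\kappa|\ge\frac{1+h/d}{24\pi}>8|\lambda|.$$

By Rouché's theorem, for each $\mu\in\mathbb D$ the function $\kappa-\mu\lambda$ has exactly one zero $\zeta(\mu)$ in $\Omega$, and that zero is simple. The function $\zeta$ is holomorphic and real for real $\mu$. It has the holomorphic left inverse $\kappa/\lambda$. So it maps $(-8,8)$ diffeomorphically onto a subinterval of $\mathcal G_n$.

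**Conclusion.** Put
$$A(\mu)=\frac{Q_\alpha(\zeta(\mu))}{\lambda(\zeta(\mu))}=\mu+H+\sum_{|k|\ge\sqrt2}w_k(\mu)W_k .$$
The coefficients $w_k$ depend only on $|k|$ and are real for real $\mu$. By (7.3), $|w_k|\le e^{-\Lambda(|k|-1)}\le e^{-\Lambda|k|/4}$. So (1.1) holds once $\Lambda$ is a sufficiently large absolute constant.

We have $A(-6)\le-1$ and $A(6)\ge1$, and $\lambda\circ\zeta$ has constant sign on $[-6,6]$. Thus $Q_\alpha$ is strictly definite, with opposite signs, at the two ends of $\zeta([-6,6])$. Since $Q_\alpha$ is nondecreasing, it is invertible on the rest of $\mathcal G_n$. Therefore
$$\operatorname{spec}H_{h,\alpha}\cap\mathcal G_n=\zeta(\Sigma).$$
By Theorem B, this is a thin Cantor set containing no eigenvalue. It has zero Lebesgue measure, so the spectrum on it is purely singular continuous. ∎

## 8. Proof of Theorem C

We use the standard reduction to one Landau level; compare [HS2]. Put
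$$\Pi_1=-i\partial_1+hx_2,\quad \Pi_2=-i\partial_2,\qquad X_1=x_1+\Pi_2/h,\quad X_2=x_2-\Pi_1/h.$$
The $X_i$ commute with the $\Pi_j$. Moreover $[X_1,X_2]=-i/h$ and $[\Pi_1,\Pi_2]=ih$.

So $L^2(\mathbb R^2)\cong L^2(\mathbb R)\otimes L^2(\mathbb R)$, with $H_h=\Pi_1^2+\Pi_2^2$ acting as a harmonic oscillator on the second factor. The potential becomes
$$\mathcal V=\beta\sum_{|k|=1}W_k\otimes T_k,\qquad T_k=e^{2\pi i(k_2\Pi_1-k_1\Pi_2)/h}.$$
Here $W_k=e^{2\pi ik\cdot X}$ is the Weyl representation with parameter $-4\pi^2/h$. Its flux $-2\pi/h$ is irrational.

Let $p$ be the projection onto the $n$-th oscillator state. For $|k|=1$ we have the standard identity $pT_kp=l_np$; in particular $|l_n|\le1$. For $|z-E_n|\le h$, the reduced resolvent $R(z)=(1-p)(H_h-z)^{-1}$ is holomorphic and has norm at most $1/h$.

For small $c$, the Schur complement of $H_h+\mathcal V-z$ on the range of $p$ is the convergent series
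$$\Phi(z)=E_n-z+\beta l_nH+\sum_{m\ge1}(-1)^m\,p\,\mathcal V\big(R(z)\mathcal V\big)^mp .$$
The operator $H_h+\mathcal V-z$ is invertible, or injective, exactly when $\Phi(z)$ has the same property.

The $m$-th term is a finite sum of the $W_k$. Its weighted norm, as in (1.1), is at most $(4e^{19}|\beta|)^{m+1}h^{-m}$.

Each term is also Fourier invariant. Indeed, a quarter period of the oscillator evolution conjugates $T_k$ to $T_{(-k_2,k_1)}$ and commutes with $p$ and $R(z)$. Combined with $\mathcal F$ on the first factor, it fixes $\mathcal V$.

Since $\Phi(\bar z)=\Phi(z)^*$, the family
$$A(\mu)=(\beta l_n)^{-1}\,\Phi(E_n-\beta l_n\mu)$$
has both symmetries in (1.1). Its remainder has weighted norm at most $C|\beta|/(h|l_n|)\le Cc$. So Theorem B applies when $c$ is small.

The same remainder bound shows that $\Phi(z)$ is invertible for $8|\beta l_n|\le|z-E_n|\le h$. Hence the spectrum in $[E_n-h,E_n+h]$ is $E_n-\beta l_n\Sigma$. This is a thin Cantor set containing no eigenvalue, so the spectrum on it is purely singular continuous. ∎

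## References

[AK] A. Avila, R. Krikorian, *Reducibility or nonuniform hyperbolicity for quasiperiodic Schrödinger cocycles*, Ann. of Math. 164 (2006).

[AMS] J. Avron, P. van Mouche, B. Simon, *On the measure of the spectrum for the almost Mathieu operator*, Comm. Math. Phys. 132 (1990).

[BGP1] J. Brüning, V. Geyler, K. Pankrashkin, *Cantor and band spectra for periodic quantum graphs with magnetic fields*, Comm. Math. Phys. 269 (2007).

[BGP2] J. Brüning, V. Geyler, K. Pankrashkin, *Spectra of self-adjoint extensions and applications to solvable Schrödinger operators*, Rev. Math. Phys. 20 (2008).

[BHJ] S. Becker, R. Han, S. Jitomirskaya, *Cantor spectrum of graphene in magnetic fields*, Invent. Math. 218 (2019).

[BJK1] S. Becker, S. Jitomirskaya, I. Krasovsky, *Critical almost Mathieu operator: hidden singularity, gap continuity, and the Hausdorff dimension of the spectrum*, arXiv:1909.04429 (2026 version).

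[BJK2] S. Becker, S. Jitomirskaya, I. Krasovsky, *Hidden singularity and fractal dimensions for extended Harper operators*, arXiv:2610.35822.

[Ch] W. G. Chambers, *Linear-network model for magnetic breakdown in two dimensions*, Phys. Rev. 140 (1965).

[dHS] P. de la Harpe, G. Skandalis, *Déterminant associé à une trace sur une algèbre de Banach*, Ann. Inst. Fourier 34 (1984).

[Ge] V. A. Geyler, *The two-dimensional Schrödinger operator with a uniform magnetic field, and its perturbation by periodic zero-range potentials*, St. Petersburg Math. J. 3 (1992).

[GJY1] L. Ge, S. Jitomirskaya, J. You, *Kotani theory, Puig's argument, and stability of the Ten Martini Problem*, arXiv:2308.09321.

[GJY2] L. Ge, S. Jitomirskaya, J. You, *The robust Ten Martini Problem*, arXiv:2609.15812.

[HP] B. Helffer, K. Pankrashkin, *Semiclassical reduction for magnetic Schrödinger operator with periodic zero-range potentials and applications*, Asymptot. Anal. 63 (2009); arXiv:0802.1414.

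[HS1] B. Helffer, J. Sjöstrand, *Semi-classical analysis for Harper's equation III: Cantor structure of the spectrum*, Mém. Soc. Math. France 39 (1989).

[HS2] B. Helffer, J. Sjöstrand, *Équation de Schrödinger avec champ magnétique et équation de Harper*, Lecture Notes in Physics 345, Springer, 1989.

[La] Y. Last, *Zero measure spectrum for the almost Mathieu operator*, Comm. Math. Phys. 164 (1994).

[LWYZ] X. Li, Z. Wang, J. You, Q. Zhou, *Transfer operators, canonical center dynamics, and spectral applications for long-range operators*, arXiv:2606.29154.

[Ma] A. S. Markus, *Introduction to the Spectral Theory of Polynomial Operator Pencils*, Amer. Math. Soc., 1988.

[Sz] G. Szegő, *Orthogonal Polynomials*, 4th ed., Amer. Math. Soc., 1975.
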